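\documentclass{article}
\usepackage{a4wide}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ff}{\mathfrak{f}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Breakdown of weak solutions for the three-dimensional motion of a smooth rigid body in an incompressible viscous fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the three-dimensional Navier--Stokes equations coupled with a freely moving rigid body need not have a global weak solution. We construct a $C^\infty$ container, a $C^\infty$ body starting at rest away from the wall, and an arbitrarily small $C^\infty$ force, for which no weak solution satisfying the energy inequality exists beyond a finite time. The test functions are the finite-dissipation fields that are rigid on the body. In two dimensions this formulation has global solutions, collisions included. The example extends to any number of bodies and settles in the negative an existence problem left open by Bost, Cottet and Maitre. No law for forces acting at the contact points restores existence. If the body touches the wall initially, existence can fail on every time interval, with no force and without assuming the energy inequality.
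\end{abstract}

\section{Introduction}

This paper deals with the lifespan of weak solutions for a rigid body moving in a viscous incompressible fluid, with no-slip conditions, in a bounded three-dimensional container. The usual weak formulation regards fluid and solid as one medium with piecewise constant density. The momentum equation is tested in the space where the velocity itself lives, that of divergence-free $H^1_0$ fields which are rigid on the solid. As long as there is no contact, Leray's existence theory carries over \cite{DE,CST,GLS}. Bost, Cottet and Maitre \cite{BCM} obtained these solutions as limits of a penalization method. They recorded as open the existence of global weak solutions for several bodies, collisions included, in three dimensions.

Two kinds of results go past contact. The first kind keeps the full space of test functions. It is due to Hoffmann and Starovoitov \cite{HS} for one ball in three dimensions, and to San Mart\'in, Starovoitov and Tucsnak \cite{SST} for several bodies of any smooth shape in two dimensions. The second kind, due to Feireisl \cite{F} and refined in \cite{BFRZ}, covers arbitrary bodies in three dimensions, but uses only test functions that are rigid on a \emph{neighbourhood} of each body. Bodies which touch may then be welded together for ever, and this is how the solutions are built. In three dimensions the difference matters. A smooth body touching a wall can spin about the common normal with finite dissipation \cite{HS,S1}, and the smaller class of test functions contains no equation for this spin.

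We prove that the restriction cannot be removed. With the full class of test functions global existence is false in three dimensions, already for one body and smooth data.

The body and the container form a bayonet lock. A smooth force slides the body into a slot, which it fits exactly, and brings the whole system to rest at the instant of contact. Gravity is then switched on. The body cannot go back up the slot, and it can only turn about the line through the contact points. After a certain angle the rotation is geometrically blocked. Yet the viscous resistance to it stays bounded up to the blocking angle, so that nothing can balance the torque of gravity.

That smooth bodies can touch by sliding, although a ball cannot hit a plane \cite{HT1}, was discovered by Hillairet and Takahashi \cite{HT2}, and our approach path is a grazing collision in their sense. Steering a body into contact by a chosen force goes back to Starovoitov \cite{S2}, who used a force in $H^{-1}$ to prove non-uniqueness. Cutting off a vector potential across the gap is a standard device in this subject, see \cite{GH,HT1} and the survey \cite{O}. The locking mechanism, the finite resistance at a blocked contact, and the construction of a force that stays smooth through the collision are, to our knowledge, new.

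Section 2 gives the weak formulation, the geometry and the results. Section 3 proves the main theorem. Section 4 treats initial contact and several bodies, and Section 5 compares the results with the known existence theorems. Three technical lemmas are proved in the appendix.

\section{Weak formulation and main results}

Let $\Omega$ and $S$ be bounded smooth domains of $\R^3$, the container and the reference shape of the body. The fluid has density $\rho_f>0$ and viscosity $\mu>0$, and the body has density $\rho_s>0$. A bounded force $g$ per unit mass acts on both.

\subsection{Weak formulation}

A \emph{placement} is a map $X(x)=P+Rx$ with $P\in\R^3$ and $R\in SO(3)$. It is \emph{admissible} if $X(S)\subset\Omega$; the boundaries may touch. With $D(v)$ the symmetric gradient, let
$$\V=\{v\in H^1_0(\Omega)^3:\ \dv v=0\},\qquad \K(X)=\{v\in\V:\ D(v)=0\text{ in }X(S)\}.$$
Fields are extended by zero outside $\Omega$. Let $X^0$ be admissible, $u^0\in\K(X^0)$ and $Q=(0,T)\times\Omega$. A \emph{weak solution} on $(0,T)$ is a pair $(X,u)$ with the following properties.
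\begin{itemize}
\item[(i)] $X$ is a Lipschitz curve of admissible placements with $X(0)=X^0$. The velocity $u$ belongs to $L^\infty(0,T;L^2)\cap L^2(0,T;\V)$, and $u(t,X(t)x)=\partial_tX(t)x$ on $S$ for a.e.\ $t$. We let $\rho=\rho_s$ in $X(t)(S)$ and $\rho=\rho_f$ elsewhere, so that $\partial_t\rho+\dv(\rho u)=0$.
\item[(ii)] For all $\xi\in H^1(Q)\cap L^\infty(0,T;\V)\cap C(\overline Q)$ with $\xi(T)=0$ and $\xi(t)\in\K(X(t))$ for a.e.\ $t$,
\begin{equation}\label{weak}
\int_0^T\!\!\int_\Omega\Big[\rho u\cdot\partial_t\xi+\big(\rho u\otimes u-2\mu D(u)\big):D(\xi)+\rho g\cdot\xi\Big]+\int_\Omega\rho(0)u^0\cdot\xi(0)=0 .
\end{equation}
\end{itemize}
We call it a \emph{Leray--Hopf solution} if in addition, for a.e.\ $t$,
\begin{equation}\label{energy}
\frac12\int_\Omega\rho|u|^2(t)+2\mu\int_0^t\!\!\int_\Omega|D(u)|^2\le\frac12\int_\Omega\rho(0)|u^0|^2+\int_0^t\!\!\int_\Omega\rho g\cdot u .
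\end{equation}

Every solution in the sense of \cite{SST,BCM} is a weak solution in this sense. There the characteristic function of the solid is transported by $u$. Since $u$ agrees on the solid with a rigid field, that function is also transported by the rigid field, which gives (i). Those papers allow all $\xi\in H^1(Q)$ with $\xi(t)\in\K(X(t))$. We use fewer test functions, which can only strengthen a non-existence statement.

\subsection{The body and the container}

Write $x=(x',x_3)$, and let $R_\theta$ be the rotation of angle $\theta$ about the $x_3$-axis. Set $\theta_*=\pi/6$, $\alpha=1/16$, and
$$\gamma(x')=x_2^5-\tfrac1{32}x_1^2,\qquad m(x')=x_1+x_2^2,\qquad m_\theta(x')=m(R_{\theta_*-\theta}x').$$
In the thin cylinder $\mathcal C=\{|x'|<r_0,\ |x_3|<7/2\}$, wall and body alternate in layers:
\begin{equation}\label{layers}
\begin{aligned}
\mathcal C\setminus\Omega&=\mathcal C\cap\Big(\{|x_3|\le1-\alpha|x'|^2\}\cup\{2+\gamma(x')\le|x_3|\le3-x_1^2-x_2^5\}\Big),\\
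\mathcal C\cap S&=\mathcal C\cap\Big(\{1+\gamma(-x')<|x_3|<2-\alpha|x'|^2\}\cup\{|x_3|>3+m_0(x')^2\}\Big).
\end{aligned}
\end{equation}
For the rotated body $R_\theta S$, the widths of the gaps at the heights $\pm1,\pm2,\pm3$ are
$$G^1_\theta=\alpha|x'|^2+\gamma(-R_{-\theta}x'),\qquad G^2_\theta=\alpha|x'|^2+\gamma(x'),\qquad G^3_\theta=x_1^2+x_2^5+m_\theta^2 .$$
We fix $r_0$ so small that, for $0\le\theta\le\theta_*$ and $|x'|\le r_0$,
\begin{equation}\label{gaps}
G^1_\theta,\ G^2_\theta\ge c|x'|^2,\qquad G^3_\theta\ge c\,(x_1^2+m_\theta^2+|x_2|^5).
\end{equation}
Only the last bound, for $x_2<0$, needs an argument. We have
\begin{equation}\label{ridge}
m_\theta(0,x_2)=x_2\sin(\theta-\theta_*)+x_2^2\cos^2(\theta-\theta_*).
\end{equation}
For $x_2<0$ both terms are nonnegative, so $x_2^4\le C(x_1^2+m_\theta^2)$, and this absorbs $x_2^5$.

If $\theta$ is slightly larger than $\theta_*$, then (\ref{ridge}) vanishes at some small $x_2<0$, where $G^3_\theta=x_2^5<0$. Thus \emph{$R_\theta$ is not admissible for $\theta$ slightly larger than $\theta_*$}.

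We complete the sets (\ref{layers}) to $C^\infty$ domains with three properties.
\begin{itemize}
\item[(G1)] $\Omega$ and $S$ are invariant under the reflection $x_3\mapsto-x_3$.
\item[(G2)] For $0\le\theta\le\theta_*$, the set $R_\theta\overline S\setminus\Omega$ consists of the six points $(0,0,\pm k)$, $k=1,2,3$.
\item[(G3)] The centroid $x_G$ of $S$ satisfies $e_1\cdot R_\theta x_G<0$ for $0\le\theta\le\theta_*$.
\end{itemize}
To do so, cap the outer layers at $|x_3|=4$ and round off the seven layers just outside $\mathcal C$, where the gaps are uniformly positive. Join the three wall layers to the boundary of a large ball by thin horizontal rods in the direction $e_1$. Join the four body layers to a block by thin horizontal rods in the direction $-e_1$. Take the block so large that $x_G$ is close in direction to $-e_1$, and smooth the junctions.

Let $X_d(x)=x+de_2$ and $S_d=S+de_2$. We shall see that $\overline{S_d}\subset\Omega$ for small $d>0$.

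\begin{theorem}\label{main}
Let $\Omega$ and $S$ be as above, and let $\mu,\rho_f,\rho_s>0$ with $\rho_s\ne\rho_f$. There exist $\delta>0$ with $\overline{S_\delta}\subset\Omega$, a force $g\in C^\infty([0,\infty)\times\overline\Omega)$ and $T<\infty$ such that the problem with $X^0=X_\delta$ and $u^0=0$ has no Leray--Hopf solution on $(0,T)$.

The force vanishes near $t=0$ and is a constant vector for $t\ge2$. For any $k$, the data can be chosen so that $\|g\|_{C^k}$ is arbitrarily small.
\end{theorem}

\begin{corollary}\label{several}
For every $N\ge2$ there is such an example with $N$ smooth bodies, initially at rest and at positive distance from one another and from the wall.
\end{corollary}

\begin{theorem}\label{initial}
Let $\Omega$ and $S$ be as above and $X^0=R_{\theta_*}$. There is a continuous $u^0\in\K(X^0)$ such that, for all $\mu,\rho_f,\rho_s>0$ and all bounded $g$, in particular $g=0$, no weak solution exists on any interval $(0,T)$. The energy inequality is not assumed here.
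\end{theorem}

One might hope to save existence by adding a collision law. Suppose that the wall exerts on the body a force given by a vector measure $\Lambda$ on the set of contact points in space-time. It may be normal, frictional, adhesive or impulsive. It adds the term $\int\xi\cdot d\Lambda$ to (\ref{weak}). This term is zero, because our test functions are continuous and vanish on $\partial\Omega$. The three statements therefore hold for all such laws at once.

\section{Proof of Theorem \ref{main}}

Dividing the equations by $\rho_f$, we assume $\rho_f=1$. A vector field is called \emph{symmetric} if it is invariant under the reflection in (G1), and \emph{antisymmetric} if the reflection changes its sign. The symmetric rigid fields form the space $\mathcal R=\operatorname{span}\{e_1,e_2,e_3\times x\}$.

\subsection{Admissible placements}

Let $\Gamma=\{R_\theta:0\le\theta\le\theta_*\}$, and let $h(X)=e_2\cdot(Xx_G-x_G)$. This will be the height of the centroid when gravity acts.

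\begin{lemma}\label{lock}
There is a neighbourhood $\mathcal N$ of $\Gamma$ in which every admissible $X$ is of one of two types: either $X=R_\theta$ with $\theta\le\theta_*$, or $X=X_d+O(d^{3/2})$ with $d>0$ small. The admissible $X\in\mathcal N$ with $h(X)\le0$ are exactly those of $\Gamma$.
\end{lemma}

\begin{proof}
Let $X(x)=P+Rx$ with $P=(p,P_3)$, and let $\nu=R^Te_3$. Near $\Gamma$, both $P$ and $\nu'$ are small, and $R=R_\theta+O(|\nu'|)$ for some $\theta$ near $[0,\theta_*]$.

Take $y=8\nu'$ and $Y=(y,2-\alpha|y|^2)$. The points $\pm Y$ belong to $\overline S$, so $X(\pm Y)\in\overline\Omega$. With $v=(RY)'=O(|\nu'|)$, this reads
\begin{equation}\label{two}
\nu\cdot Y\pm P_3\le2+\gamma(p\pm v).
\end{equation}
Since $1-|\nu'|^2\le\nu_3\le1$,
$$\nu\cdot Y\ge2-2|\nu'|^2+\nu'\cdot y-\alpha|y|^2=2+2|\nu'|^2 .$$
On the other hand, for $\mathcal N$ small,
$$\gamma(p+v)+\gamma(p-v)\le2\gamma(p)+20p_2^3v_2^2+10p_2v_2^4\le2\gamma(p)+2|\nu'|^2 .$$
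Adding the two inequalities (\ref{two}) gives $|\nu'|^2\le\gamma(p)$. Hence $d:=p_2\ge0$ and $|p_1|+|\nu'|\le Cd^{5/2}$. Then (\ref{two}) gives $|P_3|\le Cd^5$.

Next, the points $\pm(y,1-\alpha|y|^2)$ lie outside $\Omega$, so their images under $X^{-1}$ lie outside $S$. The same computation, with $R^T$ in place of $R$ and height $1$ in place of $2$, gives $\gamma((R^TP)')\ge0$. Thus $|e_1\cdot R^TP|\le Cd^{5/2}$. As $e_1\cdot R^TP=d\sin\theta+O(d^{5/2})$, we get
$$d\,|\sin\theta|\le Cd^{5/2}.$$

If $d>0$, then $|\theta|\le Cd^{3/2}$, so $X$ is of the second type and $h(X)=d+O(d^{3/2})>0$. If $d=0$, then $X=R_\theta$, and $\theta\le\theta_*$ by the remark following (\ref{ridge}). Finally $\frac{d}{d\theta}h(R_\theta)=e_1\cdot R_\theta x_G<0$ by (G3), so $h(R_\theta)\le0$ if and only if $\theta\ge0$.
\end{proof}

\subsection{Estimates up to contact}

The next two lemmas are proved in the appendix. The first concerns the sliding motion. Let $F_d=\Omega\setminus\overline{S_d}$. Given a vector field $b(d,x)$ and a weight $H(d,x)>0$, put
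$$L=-d\,\partial_d+b\cdot\nabla .$$
Denote by $\Sigma^k$ the class of smooth functions on $\{0<d\le\bar d,\ x\in\overline{F_d}\}$ with the following property: after applying any number of operators $L$ and $j$ space derivatives, in any order, the result is $O(H^{k-j})$. Clearly $L\Sigma^k\subset\Sigma^k$, $\nabla\Sigma^k\subset\Sigma^{k-1}$ and $\Sigma^k\Sigma^l\subset\Sigma^{k+l}$.

\begin{lemma}\label{slide}
There is $\bar d\in(0,1/2)$ such that $\overline{S_d}\subset\Omega$ for $0<d\le\bar d$, and there are a bounded weight $H$ and a symmetric field $b$ with the following properties.
\begin{itemize}
\item[(a)] $L$ is tangent to $\{(d,x):x\in\partial F_d\}$, and $b,\nabla b\in\Sigma^0$.
\item[(b)] $\|v/H\|_{L^2}\le C\|\nabla v\|_{L^2}$ for $v\in H^1_0(F_d)$, and $\int_{F_d}H^{-2}\le C|\log d|$.
\item[(c)] For $r\in\mathcal R$ there is a symmetric field $W_r(d,\cdot)\in\V$, linear in $r$ and smooth in $(d,x)$, such that $W_r=r$ on $S_d$ and $W_r\in\Sigma^0$.
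\end{itemize}
\end{lemma}

The second lemma says that the resistance to spinning stays bounded up to and including the blocking angle.

\begin{lemma}\label{spin}
For $0\le\theta\le\theta_*$ there is $\Xi_\theta\in\K(R_\theta)$, equal to $e_3\times x$ on $R_\theta S$ and continuous in $(\theta,x)$, such that
$$\|\nabla\Xi_\theta\|_{L^2}\le C,\qquad\|\Xi_\theta-\Xi_{\theta'}\|_{L^2}\le C|\theta-\theta'| .$$
\end{lemma}

\subsection{Driving the body into contact}

Fix a smooth nondecreasing function $\sigma$ on $[0,1)$, equal to $0$ on $[0,1/4]$ and to $1/(1-t)$ on $[1/2,1)$. For $0<\delta\le\bar d$ put
$$d=d(t)=\delta e^{-\sigma(t)},\qquad\lambda=\sigma',\qquad\tau=1-t .$$
In this subsection no constant depends on $\delta$. We often use that $\tau^{-N}|\log d|^Nd^\eps$ is bounded for all $N$ and all $\eps>0$. Let $\bar\rho$ be the density associated with $X_{d(t)}$.

\begin{proposition}\label{control}
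For $\delta$ small there are $g\in C^\infty([0,1]\times\overline\Omega)$ and a velocity $U$ on $[0,1)\times\Omega$, both zero for $t\le1/4$, such that:
\begin{itemize}
\item[(a)] each space-time derivative of $g$, including $g$ itself, is $O(d(t)^{1/4})$;
\item[(b)] $U(t)\in\V$, $U=d'e_2$ on $S_{d(t)}$, and $\|U(t)\|_{L^2}\to0$ as $t\to1$;
\item[(c)] $\|\nabla U\|_{L^\infty}$ and $\|\partial_tU\|_{L^2}$ are bounded on compact subsets of $[0,1)$;
\item[(d)] for all $t<1$ and all $\xi\in\K(X_{d(t)})$,
\begin{equation}\label{strong}
\int_\Omega\bar\rho\,(\partial_tU+U\cdot\nabla U-g)\cdot\xi+2\mu\int_\Omega D(U):D(\xi)=0 .
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
We prescribe the motion of the body and solve the fluid equations with a feedback force. The feedback is smoothing in space, and strong enough to stop the fluid at $t=1$.

\medskip\noindent\textbf{Step 1: a fixed function space.}
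Let $\mathcal D=\partial_t+\lambda b\cdot\nabla$. It acts as $\lambda L$ on functions of $(d(t),x)$. By Lemma \ref{slide}(a), its flow $\Phi_t$ is a diffeomorphism from $\overline{F_\delta}$ onto $\overline{F_{d(t)}}$. Let $V_0$ be the space of divergence-free fields in $H^1_0(F_\delta)$. The Piola transform
$$\hat v=\big(\nabla\Phi_t\,v/\det\nabla\Phi_t\big)\circ\Phi_t^{-1}$$
maps $V_0$ onto the corresponding space on $F_{d(t)}$ and preserves symmetry. We extend $\hat v$ by zero and use the time-dependent norms
$$\|v\|_0=\|\hat v\|_{L^2},\qquad\|v\|_1=\|\nabla\hat v\|_{L^2}.$$
For fixed $v$ we have $\mathcal D\hat v=\lambda B\hat v$, with $B=\nabla b-(\dv b)I\in\Sigma^0$. Also $[\mathcal D,\partial_k]=-\lambda\,\partial_kb\cdot\nabla$. By induction,
\begin{equation}\label{piola}
|\mathcal D^j\hat v|\le C_j\tau^{-2j}|\hat v|,\qquad|\mathcal D^j\nabla\hat v|\le C_j\tau^{-2j}\big(|\nabla\hat v|+|\hat v|/H\big).
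\end{equation}
Integrals over the fluid are differentiated by the rule
\begin{equation}\label{reynolds}
\frac d{dt}\int_{F_{d(t)}}\phi=\int_{F_{d(t)}}(\mathcal D\phi+\lambda\phi\dv b).
\end{equation}

\medskip\noindent\textbf{Step 2: the damped problem.}
Let $w=d'(t)W_{e_2}(d(t),\cdot)$. Let $K_t=\tau^{-6}e^{\tau^6\Delta}$, where $e^{s\Delta}$ is the heat semigroup of $\R^3$. Every derivative of the kernel of $K_t$ is bounded by a power of $1/\tau$. We look for $U=w+\hat v$, with $v(t)\in V_0$ and $v(0)=0$, solving the Navier--Stokes equations in $F_{d(t)}$ with the force $f=-K_t\hat v$. This means
\begin{equation}\label{damped}
\fm(v',\varphi)+\fa(v,\varphi)+\fc(v,\varphi)+\fn(v,v,\varphi)=\ff(\varphi)\qquad\text{for all }\varphi\in V_0,
\end{equation}
where, with integrals over $F_{d(t)}$,
\begin{align*}
\fm(v,\varphi)&=\int\hat v\cdot\hat\varphi,\qquad\qquad\fa(v,\varphi)=\int\mu\nabla\hat v:\nabla\hat\varphi+K_t\hat v\cdot\hat\varphi,\\
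\fc(v,\varphi)&=\int\big[\lambda(B\hat v-b\cdot\nabla\hat v)+w\cdot\nabla\hat v+\hat v\cdot\nabla w\big]\cdot\hat\varphi,\\
\fn(v,\psi,\varphi)&=\int(\hat v\cdot\nabla\hat\psi)\cdot\hat\varphi,\qquad\ff(\varphi)=-\int(\partial_tw+w\cdot\nabla w)\cdot\hat\varphi+\mu\nabla w:\nabla\hat\varphi .
\end{align*}
Since $\frac\mu2|k|^2+\tau^{-6}e^{-\tau^6|k|^2}\ge c\tau^{-6}$ for all $k\in\R^3$, Plancherel's theorem gives
\begin{equation}\label{coercive}
\fa(v,v)\ge\tfrac\mu2\|v\|_1^2+c\tau^{-6}\|v\|_0^2 .
\end{equation}
By Lemma \ref{slide}, $\mathcal D^jw=O(d\tau^{-N_j})$, while $\mathcal D^j\nabla w$ and $\mathcal D^j\partial_tw$ are $O(d\tau^{-N_j}/H)$. We combine this with (\ref{piola}), (\ref{reynolds}), Lemma \ref{slide}(b) and the Poincar\'e and Sobolev inequalities in $H^1_0(\Omega)$. For fixed arguments we obtain
\begin{equation}\label{forms}
\begin{gathered}
|\fm'(v,\varphi)|\le C\tau^{-2}\|v\|_0\|\varphi\|_0,\qquad\Big|\frac d{dt}\|v\|_1^2\Big|\le C\tau^{-2}\|v\|_1^2,\qquad|\fc(v,\varphi)|\le C\tau^{-2}\|v\|_1\|\varphi\|_0,\\
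|\fn(v,\psi,\varphi)|\le C\|v\|_1\|\psi\|_1\|\varphi\|_1,\qquad|\ff^{(j)}(\varphi)|\le C_jd^{3/4}\|\varphi\|_1 .
\end{gathered}
\end{equation}
In the same way, the $j$-th time derivatives of $\fm,\fa,\fc,\fn$ have norm at most $C_j\tau^{-N_j}$ with respect to $\|\cdot\|_1$. For the term with $K_t$, apply (\ref{reynolds}) in both variables of the double integral.

\medskip\noindent\textbf{Step 3: estimates of all time derivatives.}
Let $v$ be a Galerkin approximation of (\ref{damped}) in a finite-dimensional space of symmetric fields, and put $v_j=\partial_t^jv$. It vanishes for $t\le1/4$. Consider the maximal interval on which
\begin{equation}\label{boot}
\|v_0\|_1+\|v_1\|_1<\eps_0,
\end{equation}
where $\eps_0$ is small in terms of $\mu$ and the bound for $\fn$. Let $\beta_j=\frac12+2^{-j-2}$. We claim that on this interval
\begin{equation}\label{claim}
\int_0^td^{-2\beta_j}\|v_j\|_1^2\le C_j\quad(j\ge0),\qquad\|v_{j-1}\|_1\le C_jd^{1/2}\quad(j\ge1).
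\end{equation}

Assume (\ref{claim}) for all indices less than $j$. Differentiate (\ref{damped}) $j$ times and take $\varphi=v_j$. The terms $\fn(v_j,v,v_j)$ and $\fn(v,v_j,v_j)$ are absorbed thanks to (\ref{boot}). Every other trilinear term contains, besides the test function, two factors $v_k,v_l$ with $k,l<j$ and $k+l\le j$. The smaller index is at most $\max(1,j-2)$, so that factor is bounded, by (\ref{boot}) or by the induction hypothesis. With (\ref{coercive}), (\ref{forms}) and Young's inequality we get
$$\frac12\frac d{dt}\|v_j\|_0^2+\frac\mu4\|v_j\|_1^2+\big(c\tau^{-6}-C_j\tau^{-4}\big)\|v_j\|_0^2\le C_jd^{3/2}+C_j\tau^{-N_j}\sum_{k<j}\|v_k\|_1^2 .$$
Multiply by $d^{-2\beta_j}$, whose logarithmic derivative is $O(\tau^{-2})$. The coefficient $c\tau^{-6}-C_j\tau^{-4}$ is bounded from below on $(0,1]$, whatever the value of $C_j$. The weighted right-hand side has bounded integral, because $\beta_j\le3/4$ and $\tau^{-N_j}d^{-2\beta_j}\le C_jd^{-2\beta_k}$ for $k<j$. Gronwall's lemma gives the first bound in (\ref{claim}). The second follows by integrating
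$$\frac d{dt}\big(d^{-2\beta_j}\|v_{j-1}\|_1^2\big)\le Cd^{-2\beta_j}\big(\|v_j\|_1^2+\tau^{-2}\|v_{j-1}\|_1^2\big).$$

In particular $\|v_0\|_1+\|v_1\|_1\le C\delta^{1/2}$. For small $\delta$, (\ref{boot}) therefore holds on all of $[0,1)$. The bounds do not depend on the Galerkin space, and $V_0$ embeds compactly in $L^4$. Passing to the limit, we get a symmetric $v\in C^\infty([0,1);V_0)$ with
\begin{equation}\label{flat}
\|\partial_t^jv\|_1\le C_jd^{1/2}\qquad\text{for all }j\ge0,
\end{equation}
which solves (\ref{damped}) for symmetric $\varphi$. For antisymmetric $\varphi$ every term vanishes.

Property (b) is now clear. For (c), note that in the fluid
$$\partial_tU=\partial_tw+\widehat{v'}+\lambda(B\hat v-b\cdot\nabla\hat v).$$
At each time, $U$ solves a stationary Stokes problem in the smooth domain $F_{d(t)}$, with smooth boundary values and right-hand side $f-\partial_tU-U\cdot\nabla U$. The $W^{2,q}$ estimates for this problem \cite[Ch.~I, \S2]{T} give successively $U\in W^{2,3/2}$, $W^{2,2}$ and $W^{2,6}\subset C^1$, locally uniformly in $t<1$.

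\medskip\noindent\textbf{Step 4: the force.}
By (\ref{piola}), (\ref{reynolds}), (\ref{flat}) and the bounds on the kernel, each derivative of $f=-K_t\hat v$ on $[0,1)\times\R^3$ is $O(d^{1/4})$.

It remains to enforce Newton's laws. For $r\in\mathcal R$ let
$$\Lambda_r(t)=\int_\Omega\bar\rho\,(\partial_tU+U\cdot\nabla U-f)\cdot W_r+2\mu\int_\Omega D(U):D(W_r).$$
In the fluid, $\mathcal D^jU$, $\mathcal D^j\nabla U$ and $\mathcal D^j\partial_tU$ are $O(d^{1/3})$ in $L^2$. Moreover $\mathcal D^jW_r$ is $O(\tau^{-2j})$ in $L^\infty$, and $\mathcal D^j\nabla W_r$ is $O(\tau^{-2j}|\log d|^{1/2})$ in $L^2$. The body contributes $\rho_s\int_{S_d}(d''e_2-f)\cdot r$. Hence $\Lambda_r^{(j)}=O(d^{1/4})$ for every $j$.

Decreasing $\bar d$ if necessary, fix a nonzero smooth $\zeta\ge0$, even in $x_3$ and supported in all the sets $S_d$. Define $r_t\in\mathcal R$ by
$$\rho_s\int\zeta\,r_t\cdot r=\Lambda_r(t)\qquad\text{for all }r\in\mathcal R,$$
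and put $g=f+\zeta r_t$. Then (a) holds, and $g$ extends smoothly to $t=1$, where all its derivatives vanish.

Identity (\ref{strong}) holds for $\xi=W_r$ by the choice of $r_t$, and for $\xi=\hat\varphi$ by (\ref{damped}). Every symmetric element of $\K(X_{d(t)})$ is a sum of two such fields. For antisymmetric $\xi$ both integrals vanish. This proves (d).
\end{proof}

\subsection{The state at the time of contact}

The next lemma is a weak-strong uniqueness statement. Its proof, given in the appendix, follows the change of variables method of \cite{GS,MNR}.

\begin{lemma}\label{unique}
Let $T\ge1$ and let $g$ be given on $[0,1]$ by Proposition \ref{control}. Every Leray--Hopf solution with $X^0=X_\delta$ and $u^0=0$ satisfies $X(t)=X_{d(t)}$ and $u(t)=U(t)$ for a.e.\ $t<1$.
\end{lemma}

In particular $X(1)$ is the identity. Take $\xi=U$ in (\ref{strong}), integrate in time and use that $\|U(t)\|_{L^2}\to0$. This gives
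$$2\mu\int_0^1\!\!\int_\Omega|D(U)|^2=\int_0^1\!\!\int_\Omega\bar\rho g\cdot U .$$
Subtracting from (\ref{energy}), we find that for a.e.\ $t>1$
\begin{equation}\label{restart}
\frac12\int_\Omega\rho|u|^2(t)+2\mu\int_1^t\!\!\int_\Omega|D(u)|^2\le\int_1^t\!\!\int_\Omega\rho g\cdot u .
\end{equation}
Thus no energy is left over with which the body could rebound.

\subsection{Locking the body and concluding}

Let $a$ be smooth and nondecreasing, with $a=0$ for $t\le1$, $a>0$ for $t>1$ and $a=1$ for $t\ge2$. Fix any $\kappa>0$. For $t\ge1$ set
$$g=a(t)g_0,\qquad g_0=-\frac{\kappa}{(\rho_s-1)|S|}\,e_2 .$$
The resulting force is smooth on $[0,\infty)\times\overline\Omega$. It is as small as we wish in $C^k$ if $\delta$ and $\kappa$ are small.

If $\xi\in\K(X)$ equals the rigid field $r$ on $X(S)$, then $\int_\Omega\xi=0$, and therefore
\begin{equation}\label{work}
\int_\Omega\rho g_0\cdot\xi=-\kappa\,e_2\cdot r(Xx_G).
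\end{equation}

Suppose that a Leray--Hopf solution exists on $(0,T)$ with $T>2$. Constants below do not depend on $T$. Write $h(t)=h(X(t))$ and $I(t)=\int_1^ta'h$. By (\ref{work}), $\int\rho g_0\cdot u=-\kappa h'$. So (\ref{restart}) becomes
\begin{equation}\label{pot}
\frac12\int_\Omega\rho|u|^2(t)+2\mu\int_1^t\!\!\int_\Omega|D(u)|^2\le\kappa\big(I(t)-a(t)h(t)\big).
\end{equation}
Hence $ah\le I$, and $(I/a)'=a'(ah-I)/a^2\le0$ for $t>1$. Also $|I/a|\le\max_{[1,t]}|h|$, which tends to $0$ as $t\downarrow1$. It follows that $I\le0$ and $h\le0$ on $[1,T]$.

By Lemma \ref{lock}, the set of $t\in[1,T]$ with $X(t)\in\Gamma$ is relatively open. It is also closed and contains $1$. Thus
$$X(t)=R_{\theta(t)},\qquad0\le\theta(t)\le\theta_*,\qquad\text{for }1\le t\le T .$$
The function $\theta$ is Lipschitz, and $|\theta'|\le C\|u\|_{L^2}$ by (i). Since $I\le0$ and $h$ is bounded on $\Gamma$, (\ref{pot}) and Korn's inequality give
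\begin{equation}\label{bound}
\operatorname*{ess\,sup}_{1<t<T}\|u(t)\|_{L^2}^2+\int_1^T\|\nabla u\|_{L^2}^2\le C .
\end{equation}

Let $\phi(t)=\sin^2\big(\pi(t-2)/(T-2)\big)$ on $[2,T]$, and $\phi=0$ before. By Lemma \ref{spin}, $\xi=\phi(t)\Xi_{\theta(t)}$ is an admissible test function in (\ref{weak}). By (\ref{work}) and (G3), the torque of gravity is bounded from below:
$$\int_\Omega\rho g_0\cdot\Xi_\theta=-\kappa\,e_1\cdot R_\theta x_G\ge c>0 .$$
We estimate the other terms of (\ref{weak}) by Lemma \ref{spin}, and use $\int\phi=(T-2)/2$ and $\int|\phi'|=2$. This yields
$$\frac c2(T-2)\le C\int_2^T\Big(|\phi'|\,\|u\|_{L^2}+|\theta'|\,\|u\|_{L^2}+\|u\|_{L^4}^2+\|\nabla u\|_{L^2}\Big)\le C(1+\sqrt T),$$
where the last step uses (\ref{bound}) and the Poincar\'e and Sobolev inequalities. This is impossible for large $T$, and Theorem \ref{main} is proved.\qed

\section{Initial contact and several bodies}

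\paragraph{Proof of Theorem \ref{initial}.}
Take $u^0=\Xi:=\Xi_{\theta_*}$, so that the body is initially turning in the blocked direction. Let $F_*=\Omega\setminus R_{\theta_*}\overline S$, and let $\mathcal H$ be the $L^2$ closure of the divergence-free fields in $C_c^\infty(F_*)$.

We first check that every $v\in L^2(\R^3)$ which is divergence free in $\R^3$ and vanishes outside $F_*$ belongs to $\mathcal H$. By de Rham's theorem it suffices to show that $\int v\cdot\nabla p=0$ whenever $\nabla p\in L^2(F_*)$. By truncation we may assume $p$ bounded. Let $\eta_\eps$ be a cut-off vanishing in the $\eps$-balls about the six contact points, with $\|\nabla\eta_\eps\|_{L^2}^2=O(\eps)$. Since $F_*$ is smooth away from these points, $\eta_\eps p$ extends to a function in $H^1(\R^3)$. Hence $\int v\cdot\nabla(\eta_\eps p)=0$, and we let $\eps\to0$.

Suppose now that a weak solution exists. By Lemma \ref{lock}, for small $t$ we have $X(t)=R_{\theta(t)}$ with $\theta(t)\le\theta_*=\theta(0)$. So $\{\theta'\le0\}$ has positive measure in every interval $(0,\eps)$.

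Use in (\ref{weak}) the test functions $\phi(t)\Xi_{\theta(t)}$ and $\phi(t)\varphi(x)$. Here $\varphi$ runs over a countable family of divergence-free fields in $C_c^\infty(F_*)$ that is dense in $\mathcal H$, and $\phi$ is supported near $0$. As $t\to0$ outside a null set,
$$\int\rho u(t)\cdot\Xi_{\theta(t)}\to\int\rho(0)u^0\cdot\Xi,\qquad\int\rho u(t)\cdot\varphi\to\int\rho(0)u^0\cdot\varphi .$$
Choose such times $t_n\to0$ with $\theta'(t_n)\to\omega\le0$ and $u(t_n)\rightharpoonup u_*$ in $L^2$. Then $u_*-u^0$ is orthogonal to $\Xi$ and to $\mathcal H$ for the scalar product with weight $\rho(0)$.

On the other hand, $u_*-\omega\Xi$ is divergence free and vanishes outside $F_*$, so $u_*-u^0\in\R\,\Xi+\mathcal H$. Therefore $u_*=u^0$. On the body this means $\omega=1$, a contradiction.\qed

\paragraph{Proof of Corollary \ref{several}.}
With several bodies, admissible placements have disjoint interiors, and the velocity and the test functions are rigid on each body.

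Attach to $\Omega$ a distant side chamber by a narrow neck, keeping (G1). Put in it $N-1$ balls of density $\rho_f$, centred on $\{x_3=0\}$, touching nothing and too large to pass through the neck. The fields $W_r$ and $\Xi_\theta$ can be taken to vanish wherever the balls can go.

In Proposition \ref{control} we keep the balls fixed and remove them from $F_d$. In Step 4 we add, for each ball, a force supported inside it. It is defined by the same formula, with $W_r$ replaced by a fixed smooth symmetric field in $\V$ which equals $r$ on that ball and vanishes on the other bodies. In the proof of Lemma \ref{unique}, the map $\Psi_t$ is built separately near each body. Lemma \ref{lock} is unchanged. So is (\ref{work}), because the balls have the density of the fluid. The end of the proof then applies word for word.\qed

\section{Conclusion}

The existence theorem of \cite{SST} has no three-dimensional counterpart for general smooth bodies, and the theorem of \cite{HS} for a ball does not extend to all smooth shapes. For the data of Theorem \ref{main}, no approximation scheme can converge on $(0,T)$ to a Leray--Hopf solution of (\ref{weak}). In particular, the convergence theorem of \cite{BCM}, with the energy inequality for the limit, cannot be extended past contact in general.

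There is no conflict with \cite{F,BFRZ}. In their formulation our example has a global solution, in which everything stays at rest after $t=1$. The torque of gravity is then carried by a couple concentrated at the contact points, which the test functions of \cite{F} do not see. Our result shows that some such weakening of Newton's laws cannot be avoided in a general existence theorem with the energy inequality.

Theorem \ref{main} relies on an exact fit between the shapes, on the energy inequality, and on a force designed on the interval $[0,1]$. Theorem \ref{initial} needs neither of the last two, but it starts from contact. We do not know whether breakdown can occur from separated data under constant gravity alone, or for convex bodies.

\section{Appendix}

Let $\beta:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1/3]$ and to $1$ on $[2/3,\infty)$. Let $Z(x_3)$ be smooth and odd, and equal to $x_3-k$ near $x_3=k$ for $k=\pm1,\pm2,\pm3$. Each $r\in\mathcal R$ can be written $r=\curl(\psi_re_3)$, with a polynomial $\psi_r(x')$ depending linearly on $r$. Put
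$$A_r=\psi_re_3-\nabla(Z\psi_r).$$
Then $\curl A_r=r$, and
\begin{equation}\label{potential}
A_r=-(x_3-k)\nabla\psi_r\qquad\text{near }x_3=k .
\end{equation}

\paragraph{Proof of Lemma \ref{slide}.}
Near the contact points we use coordinates $(y,z)\in\R^2\times\R$:
$$\begin{array}{lll}
\text{heights }\pm1:&y=-x',&z=|x_3|-1;\\
\text{heights }\pm2:&y=x'-de_2,&z=|x_3|-2;\\
\text{heights }\pm3:&y=x'-de_2,&z=3-|x_3|.
\end{array}$$
By (\ref{layers}), in each case the fluid occupies the region
$$\ell(y)<z<\ell(y)+G(y,d),\qquad G=q(y)+(y_2+d)^5 .$$
In the first two cases $\ell=-\alpha|y|^2$ and $q=\alpha|y|^2-y_1^2/32$. In the third, $\ell=-m_0^2$ and $q=m_0^2+y_1^2$. In all cases $\ell=O(|y|^2)$, and $q$ is comparable to $|y|^2$ near $0$.

Distinguishing $|y_2|\le d/2$ from $|y_2|>d/2$, we see that for small $y$ and $d$
$$c(|y|^2+d^5)\le G\le C(|y|^2+d^5),\qquad|(d\partial_d)^jG|\le C_jd(|y|+d)^4\le C_jG\quad(j\ge1).$$
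With (G2), this shows that $\overline{S_d}\subset\Omega$ for small $d>0$.

Let $\eta=(z-\ell)/G\in[0,1]$. Locally we take $H=G$, and we define $L$ as $-d\partial_d$ at fixed $(y,\eta)$. This field is tangent to the boundary. The corresponding $b$ has horizontal part $0$ or $-de_2$, and vertical part $\pm\eta LG$.

Let $\A$ be the algebra generated by $\ell/G$, the quotients $L^jG/G$, and the functions of $(y,d,\eta)$ that are smooth up to $d=0$. Its elements are bounded. We have $Ly=0$, $L\eta=0$ and
$$G\nabla\eta=\nabla(z-\ell)-\eta\nabla G .$$
Checking on the generators, we find $L\A\subset\A$ and $G\nabla\A\subset\A$. Hence $G^k\A\subset\Sigma^k$ locally. Now $b\in\A$, and
$$\nabla(\eta LG)=(G\nabla\eta)\,\frac{LG}{G}+\eta\nabla LG\in\A .$$
Also $z=G(\ell/G+\eta)\in G\A$, so $A_r\in G\A$ by (\ref{potential}). Let $\chi$ be $\beta(\eta)$ or $1-\beta(\eta)$, whichever equals $1$ near the body. Then $\chi A_r\in G\A$, and $\curl(\chi A_r)\in\A$.

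Away from the six points, body and wall stay apart up to $d=0$. There we take for $\chi$ a smooth function of $x$, equal to $1$ near the body and to $0$ near the wall, and we take $b=-d\chi e_2$ and $H=1$. We glue the local choices of $\chi$, $b$ and $H$ by a fixed partition of unity that is even in $x_3$. This preserves the tangency of $L$. It also preserves the bounds, since on the overlaps $G$ is bounded from below and everything is smooth up to $d=0$.

This proves (a), and (c) with $W_r=\curl(\chi A_r)$. For (b), use Poincar\'e's inequality on the vertical segments of the gaps and in $\Omega$, together with
$$\int_{|y|<1}\frac{dy}{|y|^2+d^5}\le C|\log d| .\eqno\square$$

\paragraph{Proof of Lemma \ref{spin}.}
Let $r=e_3\times x$ and $\psi_r=-|x'|^2/2$. Near the contact point at height $k$, the gap between $R_\theta S$ and the wall is $\{\ell^-<x_3-k<\ell^+\}$. The functions $\ell^\pm$ are smooth in $(\theta,x')$, and $G=\ell^+-\ell^-$ is one of the $G^j_\theta$. From (\ref{layers}) and (\ref{gaps}),
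$$|\ell^\pm|\le CG\le C|x'|^2,\qquad|\partial_\theta\ell^\pm|\le C|x'|\,G^{1/2}.$$
At the heights $\pm3$ the last bound holds because $|m_\theta|\le CG^{1/2}$ and $|\partial_\theta m_\theta|\le C|x'|$.

Put $\eta=(x_3-k-\ell^-)/G$, and let $\chi_\theta$ be $\beta(\eta)$ or $1-\beta(\eta)$, whichever equals $1$ on the body. By (G2) we can glue it, as above, to a function which is smooth in $(\theta,x)$ away from the six points, equal to $1$ near $R_\theta S$ and to $0$ near the wall. Set
$$\Xi_\theta=\curl(\chi_\theta A_r)=\chi_\theta r+\nabla\chi_\theta\times A_r .$$
In the gap, (\ref{potential}) gives $|A_r|\le CG|x'|$ and $|\nabla A_r|\le C|x'|$. Differentiating $\eta$ gives
$$|\nabla^j\chi_\theta|\le CG^{-j}\ \ (j\le2),\qquad|\partial_\theta\chi_\theta|\le C|x'|G^{-1/2},\qquad|\partial_\theta\nabla\chi_\theta|\le C|x'|G^{-3/2}.$$
Therefore
$$|\Xi_\theta|\le C|x'|,\qquad|\nabla\Xi_\theta|\le C|x'|/G,\qquad|\partial_\theta\Xi_\theta|\le C|x'|^2G^{-1/2}.$$
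The first bound gives continuity at the contact points. Since the gap has thickness $G$, the third gives $\|\partial_\theta\Xi_\theta\|_{L^2}\le C$.

For the second, (\ref{gaps}) gives $G\ge c(x_1^2+|x_2|^5)$ in all cases. The integral of $|\nabla\Xi_\theta|^2$ over the gap is thus at most
$$C\int_{|x'|<r_0}\frac{x_1^2+x_2^2}{x_1^2+|x_2|^5}\,dx'\le C+C\int_{-r_0}^{r_0}|x_2|^{-1/2}\,dx_2<\infty ,$$
uniformly in $\theta$. The field $\Xi_\theta$ is bounded, and it is smooth and divergence free off six points. So it is a divergence-free element of $H^1(\R^3)$. It vanishes outside $\Omega$ and equals $r$ on $R_\theta S$.\qed

\paragraph{Proof of Lemma \ref{unique}.}
Fix $t_1<1$. Choose $\chi_0\in C_c^\infty(\R^3)$, equal to $1$ near $\overline S$, such that $\chi(t,x)=\chi_0(x-d(t)e_2)$ is supported in $\Omega$ for $t\le t_1$. We identify rigid fields with the Lie algebra of the group of placements. Let $[0,t_2]\subset[0,t_1]$ be the maximal interval on which
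$$X(t)=e^{r(t)}X_{d(t)}\qquad\text{with }|r(t)|\le\eps_1,$$
where $\eps_1$ is small. The function $r$ is Lipschitz, and $r(0)=0$.

For $r=V+\omega\times x$, the field $B_r=\frac12V\times x-\frac12|x|^2\omega$ has curl $r$. With $t$ frozen, let $\Psi_t$ be the time-one map of the field $\curl(\chi(t,\cdot)B_{r(t)})$. It is a volume-preserving diffeomorphism of $\Omega$. It equals the identity near $\partial\Omega$ and $e^{r(t)}$ near $\overline{S_{d(t)}}$. Moreover
\begin{equation}\label{psi}
\|\Psi_t-\mathrm{id}\|_{C^2}+\|\partial_t\Psi_t\|_{C^1}\le C(|r|+|r'|).
\end{equation}
Put $\tilde U=(\nabla\Psi_t\,U)\circ\Psi_t^{-1}$ and $\varphi=u-\tilde U$. Then $\tilde U(t)\in\K(X(t))$, and $\tilde U$ has the regularity stated in Proposition \ref{control}(c). After a cut-off in time it is an admissible test function. On the body, $\varphi\circ\Psi_t=\partial_te^{r(t)}$, so that
\begin{equation}\label{rdot}
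|r'|\le C\|\varphi\|_{L^2}.
\end{equation}

Consider
$$J=\int_\Omega\rho\,(\partial_t\tilde U+\tilde U\cdot\nabla\tilde U-g)\cdot\varphi+2\mu\int_\Omega D(\tilde U):D(\varphi).$$
Change variables by $\Psi_t$, noting that $\rho\circ\Psi_t=\bar\rho$. Subtract (\ref{strong}) with $\xi=(\nabla\Psi_t)^{-1}\varphi\circ\Psi_t$, which lies in $\K(X_{d(t)})$. Every remaining term contains a factor controlled by (\ref{psi}), and $g$ is Lipschitz. Hence
$$|J|\le C(|r|+|r'|)\|\varphi\|_{H^1}.$$

Now combine (\ref{energy}), the identity (\ref{weak}) tested with $\tilde U$, and the transport identity
$$\frac12\int_\Omega\rho|\tilde U|^2(t)=\int_0^t\!\!\int_\Omega\rho\,\tilde U\cdot(\partial_t\tilde U+u\cdot\nabla\tilde U).$$
For a.e.\ $t<t_2$ we obtain
$$\frac12\int_\Omega\rho|\varphi|^2(t)+2\mu\int_0^t\!\!\int_\Omega|D(\varphi)|^2\le-\int_0^tJ-\int_0^t\!\!\int_\Omega\rho\,(\varphi\cdot\nabla\tilde U)\cdot\varphi .$$
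By Korn's and Young's inequalities and (\ref{rdot}), the quantity $E=\|\varphi\|_{L^2}^2+|r|^2$ satisfies $E(t)\le C\int_0^tE$. Thus $E=0$ on $[0,t_2]$. It follows that $t_2=t_1$, and $t_1<1$ was arbitrary.\qed

\end{document}
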